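# The sharp weak-type (1,1) constant of the noncommutative Hilbert transform is π/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the best constant in the weak-type (1,1) inequality for the noncommutative Hilbert transform is π/2. This gives the sharp form of the Gohberg–Krein theorem on Volterra operators with a trace class Hermitian component. The same constant is sharp for subdiagonal algebras and for matrix-valued Hilbert transforms on the circle, the line and the integers. It is larger than Davis's scalar constant, although the scalar and noncommutative $L^p$ norms agree for $1<p<\infty$. We also disprove the conjecture of Bañuelos and Kwaśnicki that the scalar discrete Hilbert transforms have Davis's constant.

## 1. Introduction

For an operator $X$ and a trace $\tau$, put
$$\nu(\lambda;X)=\tau\big(1_{(\lambda,\infty)}(|X|)\big),\qquad \|X\|_{1,\infty}=\sup_{\lambda>0}\lambda\,\nu(\lambda;X),\qquad \|X\|_1=\tau|X|.$$
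For matrices and compact operators, $\tau$ is the usual trace, and $\|X\|_{1,\infty}=\sup_k k\,s_k(X)$, where $s_k$ are the singular values. For matrix-valued functions, $\tau$ is the integral or the sum of the matrix trace.

The Hilbert transform of a matrix, or of a block matrix, is the signed triangular truncation
$$(\mathcal HX)_{jk}=-i\operatorname{sgn}(k-j)\,X_{jk}.$$

We also consider the four standard discrete Hilbert transforms listed in [4]. They are convolutions on $\mathbb Z$, with symbols $\sigma(\xi)=\sum_n k_ne^{-in\xi}$ for $|\xi|<\pi$.

| Operator | Kernel $k_n$ | Symbol $\sigma(\xi)$ |
|---|---|---|
| $H_0$ (Hilbert) | $\frac1{\pi n}1_{n\ne0}$ | $-i\operatorname{sgn}\xi\,(1-\lvert\xi\rvert/\pi)$ |
| $H_{\rm RT}$ (Riesz–Titchmarsh) | $\frac1{\pi(n+1/2)}$ | $-i\operatorname{sgn}\xi\;e^{i\xi/2}$ |
| $H_{\rm K}$ (Kak) | $\frac2{\pi n}1_{n\text{ odd}}$ | $-i\operatorname{sgn}\xi$ |
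| $H_{\rm ADP}$ (Arcozzi–Domelevo–Petermichl) | $\frac{n}{\pi(n^2-1/4)}$ | $-i\operatorname{sgn}\xi\,\cos(\xi/2)$ |

### Previous results

Davis [7] proved that the best weak-type (1,1) constant for the Hilbert transform of real functions is
$$D=\Big(\frac8{\pi^2}\sum_{k\ge0}\frac{(-1)^k}{(2k+1)^2}\Big)^{-1}=1.3468\ldots$$
Bañuelos, Hormozi and Volberg [2] recently proved that each Riesz transform has the same constant on real functions. Bañuelos and Kwaśnicki [4, §2.4] showed that the constant of $H_0$ is at least $D$. They conjectured that it equals $D$, for $H_0$ and for the other discrete versions.

The noncommutative weak-type inequality goes back to the work of Gohberg, Krein and Matsaev on Volterra operators in the 1960s; see [12, Ch. III]. It was extended to subdiagonal algebras by Randrianantoanina [16], and to triangular truncations in semifinite algebras in [8]. These results give absolute constants without identifying the best one.

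For $1<p<\infty$, Long [15] recently showed that the noncommutative Hilbert transform has the scalar norm $\cot(\pi/2p^*)$, where $p^*=\max(p,p/(p-1))$. At the endpoint, to my knowledge, the best constant was unknown and the best lower bound was $D$.

### New results

Let $\mathcal M$ be a von Neumann algebra with a faithful normal finite trace. A weak-\* closed unital subalgebra $\mathcal A$ is *subdiagonal* [1] if $\mathcal A+\mathcal A^*$ is weak-\* dense and the trace-preserving conditional expectation $\Phi$ onto $\mathcal A\cap\mathcal A^*$ is multiplicative on $\mathcal A$. For $a,b\in\mathcal A\cap\ker\Phi$ and $x_0\in\mathcal A\cap\mathcal A^*$, the conjugate of $x=a+x_0+b^*$ is $\tilde x=-i(a-b^*)$.

**Theorem A.** The following inequalities hold.

1. For every complex square matrix $X$, $\ \|\mathcal HX\|_{1,\infty}\le\frac\pi2\|X\|_1$.
2. Let $A,B$ be self-adjoint, with $A+iB$ compact and quasinilpotent and $A$ trace class. Then $s_k(B)\le\frac{\pi}{2k}\|A\|_1$ for all $k\ge1$.
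3. For every subdiagonal algebra $\mathcal A$ and every $x\in\mathcal A+\mathcal A^*$, $\ \|\tilde x\|_{1,\infty}\le\frac\pi2\|x\|_1$.
4. Let $H$ be the Hilbert transform on $\mathbb T$ or $\mathbb R$, or one of the four operators in the table. For every $d$ and every $M_d(\mathbb C)$-valued $f\in L^1\cap L^2$, $\ \|Hf\|_{1,\infty}\le\frac\pi2\|f\|_1$.

In each statement, and for each operator in (4), the constant $\pi/2$ cannot be decreased. Here sharpness is over all matrix sizes, or over all algebras in (3).

**Theorem B.** For each of the four discrete Hilbert transforms, the best weak-type (1,1) constant $C$ on real sequences satisfies $D<C\le\pi/2$. For $H_{\rm RT}$ and $H_{\rm K}$ we have $C\ge\sqrt2$.

So the discrete and continuous weak-type constants differ for real functions, but they agree when matrices of all sizes are allowed. We do not determine the exact scalar constants in Theorem B.

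### Method

The periodic lift of Section 2 comes from the scheme of Bañuelos and Kim [3], whose Poisson-kernel version appears in [4]. They periodize a fundamental solution, and use it to lift lattice data exactly to a continuous martingale. They prove a sharp inequality there and return to the lattice by conditional expectation. Sharpness follows by dilation.

As noted in [4, §2.4], this scheme fails for weak type, because conditional expectation does not preserve weak-type bounds. Our argument uses two devices.

* We rewrite the periodic lift as a matrix pencil $B+\zeta A$ (Section 2). Pencils make sense for any pair of self-adjoint operators, and become martingales when $\zeta$ is a planar Brownian motion.
* We apply a compression $X\mapsto cXc$. This decreases every singular value, so it respects distribution functions.

The determinant inequality of Section 3 then gives the upper bounds. Only the exit law of the Brownian motion is needed, so we write the proof without stochastic calculus.

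Several ingredients have precedents. Comparing determinants with those of a dissipative operator is a classical device of Gohberg and Krein. So is realizing $a$ and $H_{\rm RT}a$ as spectra; see [12] and [5, §3]. Averages of logarithmic determinants over pencils are central in [13, 15]. The function $\Omega$ below was suggested by the extremal problem in the disc behind Tomaszewski's scalar inequality for $|f+i\tilde f|$ [17].

## 2. The periodic lift as a matrix pencil

Let $(a_m)$ be an $N$-periodic sequence of Hermitian $d\times d$ matrices. Put
$$\zeta(z)=\cot\pi z,\qquad \phi_a(z)=\frac1N\sum_{m=0}^{N-1}a_m\cot\frac{\pi(z-m)}N.$$
Let $p_m(z)=\pi^{-1}\operatorname{Im}z/|z-m|^2$ be the Poisson kernel of the upper half-plane. The partial fraction expansion of the cotangent gives
$$-\operatorname{Im}\zeta=\sum_{m\in\mathbb Z}p_m=:h,\qquad \frac{\operatorname{Im}\phi_a}{\operatorname{Im}\zeta}=\sum_{m\in\mathbb Z}a_m\frac{p_m}{h}.$$
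These are the periodic kernel and the Doob $h$-harmonic extension of $a$ used in [4]. Their heat-kernel analogues are used in [3].

Define Hermitian block matrices, indexed by $0\le j,k<N$, by
$$A_{jk}=\frac1N\sum_{m=0}^{N-1}a_me^{-2\pi i(k-j)m/N},\qquad B=\mathcal HA.$$
Let $v(z)=(e^{2\pi ikz/N})_{0\le k<N}$.

**Lemma 1.** For $z\in\mathbb C\setminus\mathbb Z$ and $\eta\in\mathbb C^d$,
$$(B+\zeta(z)A)\,(v(z)\otimes\eta)=v(z)\otimes\phi_a(z)\eta. \tag{1}$$
Moreover, $A$ is unitarily equivalent to $\bigoplus_{n=0}^{N-1}a_n$, and $B$ is unitarily equivalent to $\bigoplus_{n=0}^{N-1}\phi_a(n+\frac12)$.

*Proof.* Fix $m$ and put $q=e^{2\pi i(z-m)/N}$. Then $\zeta-i=2i/(q^N-1)$ and $\zeta+i=q^N(\zeta-i)$. Hence, for every $j$,
$$\sum_{k=0}^{N-1}\big(\zeta-i\operatorname{sgn}(k-j)\big)q^{k-j}
=i+(\zeta-i)\sum_{l=0}^{N-1}q^l
=i\,\frac{q+1}{q-1}=\cot\frac{\pi(z-m)}N .$$
Multiplying by $a_m/N$ and summing over $m$ gives (1).

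For real $t$, the vectors $N^{-1/2}v(n+t)$, $0\le n<N$, form an orthonormal basis. The definition of $A$ gives $A(v(n)\otimes\eta)=v(n)\otimes a_n\eta$. For $B$, use (1) at $z=n+\frac12$, where $\zeta=0$. ∎

## 3. A determinant inequality

Let $\mathcal M$ be a von Neumann algebra with a faithful normal finite trace $\tau$, not necessarily normalized. Put
$$L(X)=\tau(\log|X|)\in[-\infty,\infty).$$
For matrices, $L(X)=\log|\det X|$. We use the standard properties of the Fuglede–Kadison determinant [11]:
$$L(XY)=L(X)+L(Y),\qquad L(X^*)=L(X),\qquad L(e^X)=\operatorname{Re}\tau(X).$$

**Theorem 2.** Let $A,B\in\mathcal M$ be self-adjoint and let $T=A+iB$. Then
$$\tau\big(1_{[1,\infty)}(|B|)\big)+\frac12\int_0^1L(1+r^2T^2)\,(1+r^{-2})\,dr\le\frac\pi2\,\tau|A|. \tag{2}$$

The integral is defined in $[-\infty,\infty)$, since $L(1+r^2T^2)\le r^2\|T\|^2\tau(1)$.

For self-adjoint $B$ and positive invertible $K$, define
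$$\mathcal E(B,K)=\frac\pi2\tau(K)-\frac12\int_0^1L\big(1-r^2(B+iK)^2\big)(1+r^{-2})\,dr .$$
Lemma 3 reduces (2) to a lower bound for $\mathcal E$. Lemma 4 implies that $\mathcal E$ decreases under compression. Lemma 5 proves the lower bound when $B^2=1$.

### Passing to a positive operator

**Lemma 3.** Let $C,A$ be self-adjoint, let $K$ be positive and invertible, and suppose $-K\le A\le K$. Then
$$L(C+iA)\le L(C+iK)=L(C-iK).$$

*Proof.* The equality follows by taking adjoints. For the inequality, multiply on both sides by $K^{-1/2}$ to reduce to $K=1$.

Put $P=(1+A)/2$ and $Q=(1-A)/2$. These are commuting positive operators with sum $1$. With the unitary $U=(C-i)(C+i)^{-1}$, we have
$$C+iA=(P+QU)(C+i).$$
Since $PQ\ge0$,
$$\tau|P+QU|^2=\tau(P^2+Q^2)+2\operatorname{Re}\tau(PQU)\le\tau\big((P+Q)^2\big)=\tau(1).$$
The inequality $2\log t\le t^2-1$ now gives $L(P+QU)\le0$. ∎

### Averaging along the pencil

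For real $t$ define
$$\omega(t)=1+\frac{t^2-1}{2t}\log\Big|\frac{1+t}{1-t}\Big|,$$
extended continuously by $\omega(0)=0$ and $\omega(\pm1)=1$.

**Lemma 4.** The function $\omega$ is even, bounded and increasing on $[0,\infty)$. Moreover,
$$\mathcal E(B,K)=\int_{\mathbb R}\tau\,\omega(B+tK)\,\frac{dt}{\pi(1+t^2)} . \tag{3}$$

*Proof.* For $\operatorname{Im}z>0$, and with principal logarithms, put
$$\Omega(z)=-\frac12\int_0^1\log(1-r^2z^2)(1+r^{-2})\,dr.$$
Integrate by parts, using the primitive $r-1/r$ of $1+r^{-2}$. The boundary terms vanish, and
$$\Omega(z)=\int_0^1\frac{(1-r^2)z^2}{1-r^2z^2}\,dr=1+\frac{z^2-1}{2z}\log\frac{1+z}{1-z}. \tag{4}$$
For $z=t\in[0,1)$, the integral in (4) equals $\omega(t)$ and is increasing in $t$. Also $\omega(1/t)=2-\omega(t)$. This proves the first assertion.

As $z\to\infty$ in the upper half-plane, $\log\frac{1+z}{1-z}=i\pi+2/z+O(|z|^{-3})$. Therefore
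$$G(z)=\Omega(z)-\frac{i\pi}2z$$
extends continuously to the closed half-plane, including infinity, where its value is $2$. On the real line, $\operatorname{Re}G=\omega$.

The spectrum of $B+iK$ is a compact subset of the open upper half-plane. The holomorphic functional calculus and the identity $L(e^X)=\operatorname{Re}\tau(X)$ give
$$\mathcal E(B,K)=\operatorname{Re}\tau\,G(B+iK).$$
It remains to prove, for $g=G$, that
$$\tau\,g(B+iK)=\int_{\mathbb R}\tau\,g(B+tK)\,\frac{dt}{\pi(1+t^2)}. \tag{5}$$

Let $\kappa(z)=(z-i)/(z+i)$. For $\operatorname{Im}z\ge0$, the operator $B+zK$ has nonnegative imaginary part, so $\kappa(B+zK)$ is a contraction. If $g$ is a polynomial in $\kappa$, then $z\mapsto\tau\,g(B+zK)$ is bounded and continuous on the closed half-plane and holomorphic inside. For such $g$, (5) is Poisson's formula.

Polynomials are dense in the disc algebra, so $G$ is a uniform limit of such functions $g$ on the closed half-plane. Both sides of (5) pass to the limit. ∎

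The Cauchy measure in (3) is the exit law of a Brownian motion $Z$ started at $i$. Thus (5) is optional stopping for the martingale $\tau\,G(B+Z_tK)$.

### The case of a symmetry

**Lemma 5.** If $\varepsilon=\varepsilon^*$ and $\varepsilon^2=1$, then $\mathcal E(\varepsilon,K)\ge\tau(1)$ for every positive invertible $K$.

*Proof.* Put
$$Y=K^{1/2}\varepsilon K^{1/2},\qquad K_\rho=K+\rho Y,\qquad s(r)=\frac r{1-r^2}.$$
The operator $K_\rho$ is positive and invertible for $|\rho|<1$. The map $r\mapsto s(r)$ is an increasing bijection from $(0,1)$ to $(0,\infty)$. Write $r(s)$ for its inverse. We have $s^{-2}ds=(1+r^{-2})\,dr$.

Since $(1\pm r\varepsilon)^{-1}=(1\mp r\varepsilon)/(1-r^2)$,
$$1\pm r(\varepsilon+iK)=(1\pm r\varepsilon)\big(1\pm is(r)(1\mp r\varepsilon)K\big).$$
The operator $(1\mp r\varepsilon)K$ is similar to $K_{\mp r}$. Apply $L$ for both signs and add. This gives
$$L\big(1-r^2(\varepsilon+iK)^2\big)=\tau(1)\log(1-r^2)+f(s(r),r),$$
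where
$$f(s,\rho)=\tfrac12\,\tau\big[\log(1+s^2K_\rho^2)+\log(1+s^2K_{-\rho}^2)\big].$$

Integration by parts gives
$$\int_0^1\log(1-r^2)(1+r^{-2})\,dr=-2,\qquad \int_0^\infty\log(1+s^2k^2)\,\frac{ds}{s^2}=\pi k\quad(k>0).$$
In particular, $\int_0^\infty f(s,0)s^{-2}ds=\pi\tau(K)$. Consequently,
$$\mathcal E(\varepsilon,K)-\tau(1)=\frac12\int_0^\infty\big[f(s,0)-f(s,r(s))\big]\frac{ds}{s^2}
=-\frac12\int_0^\infty\!\!\int_0^{r(s)}\frac{\partial_\rho f(s,\rho)}{s^2}\,d\rho\,ds .$$

With $g_s(k)=k/(1+s^2k^2)$, differentiation under the trace gives
$$s^{-2}\partial_\rho f(s,\rho)=\tau\big[Y\big(g_s(K_\rho)-g_s(K_{-\rho})\big)\big].$$
For $k>0$ we have $\int_{s_0}^\infty g_s(k)\,ds=\frac\pi2-\arctan(s_0k)$. Also $|\tau(Yg_s(K_{\pm\rho}))|\le\|Y\|\,\tau g_s(K_{\pm\rho})$. So the double integral converges absolutely, and Fubini's theorem yields
$$\mathcal E(\varepsilon,K)-\tau(1)=\frac12\int_0^1\tau\Big[Y\Big(\arctan\big(s(\rho)K_\rho\big)-\arctan\big(s(\rho)K_{-\rho}\big)\Big)\Big]d\rho . \tag{6}$$

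For self-adjoint $P,Q$ and continuous increasing $g$,
$$\tau\big[(P-Q)(g(P)-g(Q))\big]=\iint(p-q)\big(g(p)-g(q)\big)\,d\mu(p,q)\ge0.$$
Here $\mu$ is the positive measure given by $\mu(E\times F)=\tau(1_E(P)1_F(Q))$. Since $Y=(K_\rho-K_{-\rho})/(2\rho)$, the integrand in (6) is nonnegative. ∎

### Proof of Theorem 2

Fix $\delta>0$ and let $K=|A|+\delta$. By Lemma 3,
$$L(1+r^2T^2)=L(1-rB+irA)+L(1+rB-irA)\le L\big(1-r^2(B+iK)^2\big).$$
Hence
$$\mathcal E(B,K)+\frac12\int_0^1L(1+r^2T^2)(1+r^{-2})\,dr\le\frac\pi2\tau(K). \tag{7}$$

Let $e=1_{[1,\infty)}(|B|)$. We claim that $\mathcal E(B,K)\ge\tau(e)$. If $e=0$, this follows from (3).

Otherwise let $c$ equal $|B|^{-1/2}$ on the range of $e$ and zero on its complement. Then $\|c\|\le1$. In the algebra $e\mathcal Me$, the operator $\varepsilon=cBc$ is a symmetry and $cKc$ is positive and invertible.

We use two facts about generalized singular numbers $\mu_s$ [10, §2]. First, $\mu_s(cXc)\le\mu_s(X)$. Second, $\tau\,\omega(|X|)=\int_0^\infty\omega(\mu_s(X))\,ds$, because $\omega$ is continuous and increasing with $\omega(0)=0$. Since $\omega$ is even, they give
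$$\tau\,\omega(B+tK)\ge\tau\,\omega(\varepsilon+t\,cKc)\qquad(t\in\mathbb R).$$
Apply Lemma 4 in $\mathcal M$ and in $e\mathcal Me$, and then Lemma 5 in $e\mathcal Me$:
$$\mathcal E(B,K)\ge\mathcal E_{e\mathcal Me}(\varepsilon,cKc)\ge\tau(e).$$
This proves the claim. Insert it in (7) and let $\delta\to0$. ∎

Applying Theorem 2 to $T/\lambda$ gives the form we use.

**Corollary 6.** If $T=A+iB$ satisfies $L(1+r^2T^2)\ge0$ for all $r>0$, then $\|B\|_{1,\infty}\le\frac\pi2\|A\|_1$.

## 4. The upper bounds in Theorem A

All the transforms in (1), (3) and (4) commute with taking adjoints. Replace the input $X$ by $\begin{pmatrix}0&X\\X^*&0\end{pmatrix}$ and let the transform act on each of the four entries. This doubles both sides of the inequality. So it suffices to treat self-adjoint inputs, provided we prove (1) for block matrices. In (3) we use that $M_2(\mathcal A)$ is subdiagonal in $M_2(\mathcal M)$.

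In limiting arguments we use Fatou's lemma and the lower semicontinuity of $\nu(\lambda;\cdot)$ on compact operators in the operator norm.

**Part (1).** Let $A$ be a Hermitian block matrix, with blocks of any sizes. Then $T=A+i\mathcal HA$ is block upper triangular with diagonal blocks $A_{jj}$. Thus
$$\det(1+r^2T^2)=\prod_j\det(1+r^2A_{jj}^2)\ge1,$$
and Corollary 6 applies.

**Part (2).** We use the triangular form of a compact quasinilpotent operator $T$; see [12, Ch. I] or [6, Ch. 3]. For every $\delta>0$ there are finitely many mutually orthogonal projections $E_j$, with sum $1$, such that $E_jTE_k=0$ for $j>k$ and $\|E_jTE_j\|<\delta$.

For this block decomposition of $T=A+iB$,
$$B=\mathcal HA+\sum_jE_jBE_j,\qquad\text{so}\qquad\|B-\mathcal HA\|<\delta.$$
The block form of (1) holds for the trace class operator $A$: compress $A$ by finite rank projections commuting with every $E_j$ and pass to the limit. Hence $s_k(B)\le\delta+\frac{\pi}{2k}\|A\|_1$. Let $\delta\to0$.

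**Part (3).** Subdiagonal algebras as defined above are automatically maximal [9]. They satisfy the Arveson–Jensen inequality $L(y)\ge L(\Phi y)$ for $y\in\mathcal A$ [1, 14].

For self-adjoint $x=a+x_0+a^*$, we have $T=x+i\tilde x=x_0+2a\in\mathcal A$. Therefore
$$L(1+r^2T^2)\ge L(1+r^2x_0^2)\ge0,$$
and Corollary 6 applies.

**Part (4), the circle.** For a Hermitian trigonometric polynomial $f$, the function $T=f+i\tilde f$ is an analytic matrix polynomial with $T(0)$ Hermitian. Jensen's inequality for $\det(1+r^2T(z)^2)$ verifies the hypothesis of Corollary 6 in $L^\infty(\mathbb T;M_d)$. The general case follows by approximation in $L^2$.

**Part (4), the integers.** Let $a$ be Hermitian-valued and finitely supported. After a translation, it is supported in $[0,N)$ for all large $N$. Apply Lemma 1 to its $N$-periodic extension. With part (1), this gives
$$\lambda\sum_{n\bmod N}\nu\big(\lambda;\phi_a(n+\tfrac12)\big)\le\frac\pi2\sum_m\|a_m\|_1 .$$
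For fixed $n$, we have $\phi_a(n+\frac12)\to H_{\rm RT}a(n)$ as $N\to\infty$. This proves the bound for $H_{\rm RT}$, and truncation extends it to all $a\in\ell^1$.

The operator $H_{\rm K}$ consists of two copies of $H_{\rm RT}$:
$$H_{\rm K}a(2n+1)=H_{\rm RT}\big[(a_{2m})_m\big](n),\qquad H_{\rm K}a(2n)=H_{\rm RT}\big[(a_{2m-1})_m\big](n).$$
So these two operators have the same weak-type constant in each dimension.

The other two operators have the form $a\mapsto H_{\rm RT}(\gamma*a)$, where $\gamma$ is a probability kernel. For $H_{\rm ADP}$, take $\gamma=\frac12(\delta_0+\delta_1)$. For $H_0$, as in [5, §2], take $\gamma_n=\pi^{-2}(n-\frac12)^{-2}$, whose symbol is $(1-|\xi|/\pi)e^{-i\xi/2}$. The bounds follow from $\|\gamma*a\|_1\le\|a\|_1$.

**Part (4), the line.** For $f\in C_c^\infty(\mathbb R;M_d)$, the Riemann sums
$$\frac1\pi\sum_{m\ge1}\frac{f(x-\delta m)-f(x+\delta m)}m$$
converge pointwise to $Hf(x)$ as $\delta\to0$. Apply the bound for $H_0$ to the sequence $n\mapsto f(x+\delta n)$, integrate over $0\le x<\delta$, and let $\delta\to0$. Density extends the result to $L^1\cap L^2$. ∎

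## 5. Sharpness

### The extremal matrices

Let $S$ be the $N\times N$ upper triangular nilpotent shift. Put $J=S+S^*$ and
$$T=A+iB=\begin{pmatrix}S&J\\0&S^*\end{pmatrix}.$$
Reversing the order of the last $N$ basis vectors makes $T$ strictly upper triangular. In that basis, $A$ has zero diagonal and $B=\mathcal HA$.

With the block unitary $V=\frac1{\sqrt2}\begin{pmatrix}1&1\\1&-1\end{pmatrix}$,
$$VTV=\begin{pmatrix}J&0\\0&0\end{pmatrix}+\begin{pmatrix}0&-S^*\\S&0\end{pmatrix}.$$
The first summand is Hermitian. The second is a skew-Hermitian partial isometry of rank $2N-2$. Therefore
$$\|B\|_{1,\infty}=2N-2,\qquad \|A\|_1=\|J\|_1=\sum_{k=1}^N2\Big|\cos\frac{\pi k}{N+1}\Big|\sim\frac{4N}\pi .$$
The ratio tends to $\pi/2$. This proves sharpness in (1) and (2). It also proves sharpness in (3), since the upper triangular matrices form a subdiagonal algebra.

In the basis where $T$ is strictly upper triangular, define
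$$u(t)_{jk}=e^{i(k-j)t}A_{jk}. \tag{8}$$
This is a Hermitian trigonometric polynomial of mean zero. For every $t$, the matrices $u(t)$ and $\tilde u(t)$ are unitarily equivalent to $A$ and $B$. This proves sharpness on the circle.

On the line, Plancherel's theorem gives $\|H(u1_{[0,M]})-\tilde u1_{[0,M]}\|_2^2=o(M)$. So the functions $u1_{[0,M]}$ give the same lower bound as $M\to\infty$.

### Dilation with a second frequency

For the integers we use the dilation argument of [3, 4], with one fast frequency added for use in Section 6.

Call a convolution operator $\mathcal Q$ on $\mathbb Z$ *admissible* if its kernel is real and its symbol $\sigma$ has these properties:

* $\sigma$ is bounded, and continuous on $0<|\xi|<\pi$;
* $\sigma(0\pm)=\mp i$;
* $\sigma(\pi/2)\ne0$.

All four operators in the table are admissible. Define the 4-periodic sequences
$$\beta_n=\operatorname{Re}\big((1-i)i^n\big),\qquad \alpha_n=\operatorname{Re}\frac{(1-i)i^n}{\sigma(\pi/2)} .$$
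Then $(\beta_0,\dots,\beta_3)=(1,1,-1,-1)$ and $\alpha_0+\dots+\alpha_3=0$. Integrals over $\mathbb T$ below use normalized measure.

**Lemma 7.** Let $\mathcal Q$ be admissible, and suppose $\|\mathcal Qa\|_{1,\infty}\le C\|a\|_1$ for all finitely supported sequences of Hermitian $d\times d$ matrices. Let $u,w\in L^2(\mathbb T;M_d)$ be Hermitian-valued, with $\int u=0$. Then, for all $\lambda>0$,
$$\lambda\sum_{j=0}^3\int_{\mathbb T}\nu\big(\lambda;\tilde u(t)+\beta_jw(t)\big)\,dt\le C\sum_{j=0}^3\int_{\mathbb T}\|u(t)+\alpha_jw(t)\|_1\,dt. \tag{9}$$

*Proof.* By approximation we may assume that $u$ and $w$ are trigonometric polynomials. Fix $\delta>0$. For small $\theta>0$ with $\theta/\pi$ irrational, put
$$a(n)=u(n\theta)+\alpha_nw(n\theta),\qquad b_0(n)=\tilde u(n\theta)+\beta_nw(n\theta).$$
The sequence $a$ is a finite sum $\sum_l c_le^{in\xi_l}$. Its frequencies have the form $k\theta$ with $k\ne0$, or $\pm\pi/2+k\theta$.

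Let $b(n)=\sum_l\sigma(\xi_l)c_le^{in\xi_l}$. By admissibility, we can fix $\theta$ so small that $\sigma$ is continuous at every $\xi_l$ and $\sup_n\|b(n)-b_0(n)\|\le\delta$.

Let $a_M=a1_{[1,M]}$. Plancherel's theorem and Fejér's theorem, applied to each frequency, give
$$\|\mathcal Qa_M-b1_{[1,M]}\|_{\ell^2}^2=o(M).$$
Hence $\|\mathcal Qa_M(n)-b_0(n)\|\le2\delta$ for all but $o(M)$ integers $n\in[1,M]$. It follows that
$$\lambda\sum_{n=1}^M\nu(\lambda+2\delta;b_0(n))\le C\sum_{n=1}^M\|a(n)\|_1+o(M).$$

The points $(n\theta,\ n\bmod4)$ are equidistributed in $\mathbb T\times\mathbb Z/4\mathbb Z$. Divide by $M$ and let $M\to\infty$, using lower semicontinuity on the left. Then let $\delta\to0$. ∎

Take $w=0$ and $u$ as in (8), and let $\lambda\uparrow1$. We get $2N-2\le C\|J\|_1$. So no constant below $\pi/2$ works for all $d$. This completes the proof of Theorem A. ∎

## 6. Proof of Theorem B

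The upper bound is the case $d=1$ of Theorem A(4). We prove that $C>D$ for every admissible operator. The idea is that, where the input is large, a bounded oscillation of mean zero can be added at no cost in $\ell^1$.

Let $U$ be Davis's function [7]; see also [2, §2.1]. It is the Poisson extension to the strip $|y|<1$ of the boundary values $|x|$. It is continuous on the closed strip, and
$$U(0)=\frac12\int_{\mathbb R}|t|\operatorname{sech}\frac{\pi t}2\,dt=\frac1D .$$
We have $U(x+iy)=\mathbb E|X|$, where $X$ is the real part of the exit point of Brownian motion started at $x+iy$. This variable has mean $x$ and takes both signs with positive probability. Therefore
$$U(x+iy)>|x|\qquad(|y|<1).$$

Put $\ell=2\max_j|\alpha_j|$. Let $F$ map the unit disc conformally onto the rectangle $\{|x|<\ell,\ |y|<1\}$, with $F(0)=0$. It extends continuously to the closed disc. Its boundary values are $u+i\tilde u$, with $\int u=0$.

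The set $E=\{|\tilde u|<1\}\subset\mathbb T$ corresponds to the vertical sides of the rectangle. It has positive measure, and $|u|=\ell$ on it. By the mean value property,
$$\int_{\mathbb T}|u|<\int_{\mathbb T}U\circ F=U(0)=\frac1D. \tag{10}$$

Take $w=2\cdot1_E$. Off $E$ we have $|\tilde u|=1$, and on $E$ we have $|\tilde u\pm2|>1$. Thus
$$|\tilde u+\beta_jw|\ge1\quad\text{everywhere, for every }j.$$
On the other hand, $|\alpha_jw|\le|u|$ and $\sum_j\alpha_j=0$, so
$$\sum_{j=0}^3|u+\alpha_jw|=4|u|.$$
Let $\lambda\uparrow1$ in (9), with $d=1$. We get $1\le C\int_{\mathbb T}|u|$, and (10) gives $C>D$.

Finally, for $H_{\rm RT}$ we have $\sigma(\pi/2)=e^{-i\pi/4}$, so $(\alpha_0,\dots,\alpha_3)=(\sqrt2,0,-\sqrt2,0)$. Taking $u=0$ and $w=1$ in (9) gives $4\le2\sqrt2\,C$, that is, $C\ge\sqrt2$. The operator $H_{\rm K}$ has the same constant. ∎
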